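# Hypergraphs have $O(n^k)$ minimum $k$-cut-sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $k$, we prove that every weighted $n$-vertex hypergraph has $O(n^k)$ minimum $k$-cut-sets, whatever the sizes of its edges. The bound is tight. It improves the previous bound $O(n^{2k-2})$ and answers a question of Beideman, Chandrasekaran and Wang. We also list all minimum $k$-cut-sets of an $m$-edge hypergraph in randomized time $\widetilde O(mn^k)$, improving the previous $\widetilde O(mn^{2k-2})$ time for finding one. The proof can be read as biasing random contraction by predictions, resembling the rule of Moseley, Niaparast and Singh, and shows that every hypergraph supplies sufficiently good predictions for itself.

## 1. Introduction

Let $H$ be a hypergraph with $n\ge k$ vertices, $m$ edges and positive edge weights $w_e$. A *$k$-cut-set* is the set of edges that meet at least two parts of some partition of the vertices into $k$ nonempty parts. Let $\lambda$ be the minimum weight of a $k$-cut-set. One counts cut-sets rather than partitions because a hypergraph with a single spanning edge has exponentially many optimal partitions.

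**Previous results.**

- For $k=2$ there are at most $\binom n2$ minimum cut-sets [GKP].
- For general $k$, Chandrasekaran, Xu and Yu [CXY] proved the bound $O(n^{2k-2})$. The cycle gives the lower bound $\binom nk$.
- For graphs, Gupta, Harris, Lee and Li [GHLL] proved the bound $O(n^k)$. Beideman, Chandrasekaran and Wang [BCW, Section 6] asked whether it holds for hypergraphs. The recent sharper counts of Cong and Xu [CX] and faster algorithms of Vaughn [V] concern graphs.
- To my knowledge, the fastest algorithm for unrestricted edge sizes is that of Fox, Panigrahi and Zhang [FPZ], with running time $\widetilde O(mn^{2k-2})$. Bao, Wang and Zhao [BWZ] obtained $\widetilde O(mn^k+n^{4k-3})$ for unweighted hypergraphs, conditional on a conjecture.

**New results.** Throughout, $k\ge3$ is fixed and implicit constants depend only on $k$.

**Theorem 1.** *$H$ has $O(n^k)$ minimum $k$-cut-sets.*

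**Theorem 2.** *A randomized algorithm lists all minimum $k$-cut-sets of $H$, with high probability, in time $O(mn^k\log^4n)$.*

Here arithmetic operations and uniform samples from $[0,1)$ have unit cost.

**Theorem 3.** *Let $0<p<1$. Delete each edge $e$ independently with probability $p^{w_e}$, and let $Z$ be the resulting number of components. Then*
$$p^\lambda\le\Pr[Z\ge k]\le \mathbb E\big[Z^k\mathbf 1_{Z\ge k}\big]=O(n^kp^\lambda).$$

**Method and credit.** Moseley, Niaparast and Singh [MNS] speed up Karger's contraction algorithm using a prediction $p_e$ that edge $e$ lies in the minimum cut. In the limit of large boost, they contract $e$ with probability proportional to $(1-p_e)w_e$. Our proof can be phrased in terms of this rule, with predictions generated from the instance and updated after every contraction. In this language, [CXY] predicts the cut that isolates $k-1$ random vertices. Our predictions also use cuts lying inside already contracted vertices.

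From [GHLL] we take the idea of tracking a linear number of exceptional cuts during contraction. Their cuts are defined by a threshold relative to $\lambda$. That does not suffice for hypergraphs, where nearly spanning edges can carry most of $\lambda$. Section 3 proves a local, scale-free replacement. Section 4 handles large edges without losing even a logarithmic factor. The algorithm in Section 5 uses the critical branching of [FPZ, KW].

## 2. Sound predictions

A *quotient* $K$ of $H$ is obtained by identifying vertices and discarding edges that lie inside one vertex. The other edges keep their identities and weights. Write $|K|$ for the number of vertices, and $|e|$ for the size of $e$ in $K$.

Contracting $e$ gives a quotient $K/e$ with $|K|-|e|+1$ vertices. Call $e$ *admissible* if $|K/e|\ge k$. Put
$$z_e=|K/e|/|K|,\qquad \Delta(K)=w(E(K))-\lambda .$$

We record a prediction by the numbers $q_e=1-p_e$. A vector $q\in[0,1]^{E(K)}$ is *sound* if
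$$\sum_e w_e(1-q_e)\ge\lambda,\qquad\text{equivalently}\qquad\sum_e w_eq_e\le\Delta(K).$$
Convex combinations of sound vectors are sound.

Suppose $|K|\ge k$. Isolating $k-1$ random distinct vertices gives a $k$-cut-set, so
$$\theta_e=\binom{|K|-|e|}{k-1}\Big/\binom{|K|}{k-1}$$
is sound. It is positive exactly on admissible edges. A union bound, and the inequality $\binom a{k-1}\ge((a+1)/k)^{k-1}$ for $a\ge k-1$, give
$$1-\theta_e\le 2k(1-z_e),\qquad \theta_e\ge (z_e/k)^{k-1}\ \text{ for admissible }e. \tag{1}$$

A *history* $h$ is a sequence of admissible contractions starting from $H$. Write $K_h$ for its result and $he$ for its extension by $e$. It is *terminal* if $K_h$ has no admissible edge. In that case every edge crosses every $k$-partition of $K_h$, so $E(K_h)$ is a $k$-cut-set. Otherwise $\Delta(K_h)>0$, since $\theta$ is sound.

Given a sound vector $q^h$ on each $K_h$, define $Q(\emptyset)=\mu(\emptyset)=1$ and
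$$Q(he)=Q(h)\,q^h_e,\qquad \mu(he)=\mu(h)\,w_e/\Delta(K_h).$$
Soundness gives $\sum_e\mu(he)Q(he)\le\mu(h)Q(h)$. Hence, if no history in a set $\mathcal A$ extends another,
$$\sum_{h\in\mathcal A}\mu(h)Q(h)\le1. \tag{2}$$

Our main technical result is proved in Sections 3 and 4.

**Theorem 4.** *The sound vectors $q^h$ can be chosen so that $Q(h)=\Omega\big((|K_h|/n)^k\big)$ for every history $h$.*

**Proof of Theorem 1.** Let $F$ be a minimum $k$-cut-set, and let $h$ avoid $F$. A partition defining $F$ survives in $K_h$. So $F\subseteq E(K_h)$, and the other edges of $K_h$ are admissible and have total weight $\Delta(K_h)$.

It follows that the terminal histories avoiding $F$ have total $\mu$-weight $1$, and each has $E(K_h)=F$. These sets of histories are therefore disjoint for different $F$. By Theorem 4, each contributes $\Omega(n^{-k})$ to the sum (2) over all terminal histories. ∎

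Contraction with probabilities proportional to $w_eq^h_e$ follows $h$ with probability at least $\mu(h)Q(h)$. It thus returns each $F$ with probability $\Omega(n^{-k})$.

**Proof of Theorem 3.** For the lower bound, a fixed minimum $k$-cut-set is deleted with probability $p^\lambda$.

For the upper bound, contract each edge at an independent exponential time of rate $w_e$. Let $Y_s$ be the value of $Q$ on the history at time $s$, or $0$ if fewer than $k$ vertices remain. At a history $h$, the drift of $Y_s$ is at most
$$Q(h)\Big(\sum_ew_eq_e^h-w(E(K_h))\Big)\le-\lambda Q(h).$$
Thus $\mathbb E Y_s\le e^{-\lambda s}$. At $s=\ln(1/p)$ the number of vertices is distributed as $Z$, and Theorem 4 gives the bound. ∎

## 3. A local bound on light sets

In this section $G$ is an arbitrary weighted hypergraph on a vertex set $V$. Let $\delta X$ be the set of edges meeting both $X$ and its complement, and let $d(X)=w(\delta X)$. We use the standard posimodular inequality
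$$d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y).$$

For nonempty $X$, let $\ell_j(X)$ be the minimum of $w(\delta Y_1\cup\dots\cup\delta Y_j)$ over disjoint nonempty sets $Y_1,\dots,Y_j\subseteq X$. It is $\infty$ if $|X|<j$. Define
$$\beta(X)=\min\Big\{\sum_{i=1}^s\ell_{j_i}(X):\ s\ge1,\ j_i\ge1,\ j_1+\dots+j_s=k-1\Big\}.$$
Fix a minimizing tuple $(j_1,\dots,j_s)$ and call it the *pattern* of $X$. Informally, $\beta(X)$ is the cost of cutting $k-1$ parts out of disjoint copies of $X$.

We have $\beta(X)\le(k-1)d(X)$, and $\beta(Y)\ge\beta(X)$ for nonempty $Y\subseteq X$. If $X$ is a union of vertices of a quotient of $G$, passing to that quotient preserves $d(X)$ and cannot decrease $\beta(X)$.

Call a nonempty set $X$ *light* if $d(X)<2$ and $\beta(X)\ge k$.

A set $Y$ *splits* $S$ if $\emptyset\ne Y\cap S\ne S$. Call $S$ *strong* if, for every $Y$ splitting $S$, the edges of $\delta Y$ contained in $S$ weigh more than $1$. Singletons are strong. Given a nonempty set $X$, repeatedly divide a non-strong part in two, cutting weight at most $1$ among the edges contained in that part. Fix one resulting partition of $X$ into strong sets, and call its parts the *pieces* of $X$.

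**Lemma 5.** *In (a)–(c), let $X$ be light.*

*(a) Every nonempty $Y\subseteq X$ has $d(Y)\ge1+\frac1{k-1}$, and is light if $d(Y)<2$.*

*(b) $X$ has at most $k-2$ pieces.*

*(c) Partition $X$ into nonempty sets $D$ and $P$. Let $\iota$ be the weight of the edges inside $X$ that meet both. Let $\kappa$ be the weight of the edges of $\delta X$ that miss $P$. Then $\kappa<k\iota$.*

*(d) If $S$ is strong and $\emptyset\ne T\subsetneq S$, at most $k-1$ light sets $Y$ have $Y\cap S=T$.*

*Proof.* (a) We have $(k-1)d(Y)\ge\beta(Y)\ge k$.

(b) If the dividing process reached $k-1$ parts, then $\ell_{k-1}(X)\le d(X)+k-2<k$.

(c) Write $d=d(X)$. Then $\ell_2(X)\le d+\iota$ and $\ell_1(X)\le d(P)=d-\kappa+\iota$. Suppose $k\iota\le\kappa$, and note that $\kappa\le d$. For odd $k$,
$$\beta(X)\le\tfrac{k-1}2(d+\iota)\le\tfrac k2d.$$
For even $k$,
$$\beta(X)\le(\tfrac k2-1)(d+\iota)+d-\kappa+\iota\le\tfrac k2d.$$
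Both contradict lightness.

(d) For each such $Y$, the edges of $\delta Y$ not contained in $S$ weigh less than $1$. Differences of such sets avoid $S$, so deleting the edges inside $S$ does not change their boundaries.

If two such sets were incomparable, posimodularity after this deletion would give a nonempty difference with $d<1$, contradicting (a). So the sets form a chain. If the chain had $k$ members, their consecutive differences would show that $\ell_{k-1}<k$ for the largest. ∎

The next lemma adapts the medium-cut bound of [GHLL] to hypergraphs. A graph version of Lemma 5(b) appears in [CX].

**Lemma 6.** *A light set $X$ contains $O(|X|)$ light sets.*

*Proof.* By Lemma 5(a), $X\neq V$. Identify $V\setminus X$ to one vertex. In the resulting hypergraph,

1. every bipartition has crossing weight at least $1+\frac1{k-1}$;
2. every $k$-partition has crossing weight at least $k$.

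Both properties pass to quotients. Call a nonempty proper vertex set *cheap* if $d<2$. We show by induction that a $\nu$-vertex hypergraph with these properties has at most $C\max\{\nu-k,1/k\}$ cheap sets, for a large constant $C$. This is clear for $\nu\le k$, so let $\nu>k$.

*Case 1: some cheap set and its complement both have at least $k-1$ vertices.* Divide both into pieces. By property 2, the total number $s$ of pieces is at most $k-1$. So each side has a nonsingleton piece. Let the nonsingleton pieces have sizes $a_1+1,\dots,a_r+1$, where $2\le r<k$. Put $g=k-s\ge1$, so that $\nu-k=\sum_i a_i-g$.

A cheap set splits at most one piece. It therefore survives in one of the $r$ quotients that keep the $i$th nonsingleton piece and contract all other pieces. That quotient has $s+a_i<\nu$ vertices. It remains to check that
$$\sum_i\max\{a_i-g,1/k\}\le\sum_ia_i-g .$$
If some $a_i>g$, bound each other term by its $a_j$. Otherwise the left side is at most $1\le\nu-k$.

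*Case 2: every cheap set or its complement has at most $k-2$ vertices.* It suffices to show that each vertex lies in $O(1)$ cheap sets of size at most $k-2$.

The sunflower lemma [ER] says that a sufficiently large family of sets of bounded size contains any prescribed number of sets whose pairwise intersections are all equal. So if the claim fails, there are cheap sets $Y_i=D\cup P_i$ for $0\le i\le3k$, where $D,P_0,\dots,P_{3k}$ are disjoint and nonempty.

Let $\iota_i$ be the weight of the edges of $\delta D$ contained in $Y_i$. For $i\ge1$ these edge sets are disjoint subsets of $\delta Y_0$, so $\sum_{i\ge1}\iota_i<2$. After relabelling, $\iota_i\le\frac1{k-1}$ for $1\le i\le k-2$. For these $i$,
$$w(\delta Y_i\setminus\delta D)=d(Y_i)-d(D)+\iota_i<1.$$
The partition into $D,P_1,\dots,P_{k-2}$ and the rest has crossing weight at most $d(Y_1)+\iota_1+(k-3)<k$. This contradicts property 2. ∎

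For light sets, write $X\to Y$ if $Y\subseteq X$ or $X\setminus Y$ is light. By posimodularity and Lemma 5(a), any two light sets satisfy $X\to Y$ or $Y\to X$. Lemmas 6 and 5(d) give the following fact.

> $(*)$ For light $X$, only $O(|X|)$ light sets $Y$ with $X\to Y$ are contained in $X$ or split a piece of $X$.

**Lemma 7.** *Each vertex $v$ lies in $O(z)$ light sets of size at most $z$.*

*Proof.* In any family of $s$ such sets, some $X$ has $X\to Y$ for at least $(s-1)/2$ others. By $(*)$, all but $O(z)$ of these meet $X$ in a proper subset that contains $v$ and is a union of pieces of $X$. By Lemma 5(b), at least a $2^{-k}$ fraction of those have the same intersection with $X$. Keep that subfamily and repeat.

Put $L=2k+(k+1)2^k$. If $s/z$ exceeds a large constant, this produces light sets $X_1,\dots,X_{L+1}$ and sets $\emptyset\ne D_i\subsetneq X_i$, for $i\le L$, with
$$X_i\cap X_j=D_i\qquad(i<j).$$
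The $D_i$ are nested increasingly. So $P_i=X_i\setminus D_i$ misses every $X_j$ with $j\ne i$.

Let $I_i$ be the set of edges inside $X_i$ meeting both $D_i$ and $P_i$. Define $\iota_i=w(I_i)$ and $\kappa_i$ as in Lemma 5(c). The $I_i$ are disjoint subsets of $\delta X_{L+1}$. Hence $\sum\kappa_i<k\sum\iota_i<2k$, and all but at most $2k$ indices have $\kappa_i\le1$.

An edge of $\delta X_i$ inside $X_{L+1}$ misses $P_i$. So if $\kappa_i\le1$, then $X_i$ splits no piece of $X_{L+1}$, and $D_i$ is a union of those pieces. Therefore some $k+1$ indices have the same $D_i$.

Among these, choose $j$ with $\iota_j$ smallest. For each of the other $k$ indices $i$, the edges of $I_i$ lie in $\delta X_j$ and miss $P_j$. Thus $\kappa_j\ge k\iota_j$, contradicting Lemma 5(c). ∎

**Proposition 8.** *There are $O(|V|)$ light sets.*

*Proof.* We use induction on $|V|$. If all light sets have size at most $k-2$, apply Lemma 7. Otherwise choose a light set $X$ with $|X|\ge k-1$ and, subject to this, $d(X)$ minimum.

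We claim that only $O(|X|)$ light sets $Y$ split a piece of $X$. By $(*)$, we need only count those for which $X\to Y$ fails. For such $Y$, both differences are nonempty and $d(X\setminus Y)\ge2>d(Y)$. Posimodularity gives $d(Y\setminus X)<d(X)$. So $Y\setminus X$ is light, and it has size at most $k-2$ by the choice of $X$. In particular $|Y|\le2|X|$.

By Lemma 5(a), $d(Y\setminus X)\ge1+\frac1{k-1}$. The edges of $\delta(Y\setminus X)$ that lie in $\delta Y$ weigh less than $1$, because $\delta Y$ has weight more than $1$ inside $X$. The remaining edges are contained in $Y$ and belong to $\delta X$. Thus $Y$ contains edges of $\delta X$ of total weight more than $1/k$.

Since $d(X)<2$, some edge, and hence some vertex, is contained in at least a $1/(2k)$ fraction of these sets $Y$. Lemma 7 proves the claim.

Now contract each piece of $X$. All light sets not covered by the claim survive and stay light. The number of vertices falls by at least $|X|-(k-2)\ge|X|/(k-1)$, which completes the induction. ∎

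We next remove the normalization. For $d(X)>0$ define
$$t(X)=\ln\max\Big\{1,\frac{2\beta(X)}{k\,d(X)}\Big\},$$
and put $t(X)=0$ otherwise. Then $0\le t(X)\le\ln2$, and for nonempty $X$,
$$\beta(X)\le\big(\tfrac k2+k\,t(X)\big)\,d(X). \tag{3}$$

**Proposition 9.** *There is a constant $C_0$ such that $\sum_{X\subseteq V}t(X)\le C_0|V|$.*

*Proof.* Call $X$ *$s$-light* if it is light after all weights are divided by $s$. Then
$$t(X)=\int_0^\infty\mathbf 1[X\text{ is $s$-light}]\,\frac{ds}s .$$
Let $\mathcal P_s$ be the partition of $V$ in which two vertices share a class when no set $Y$ with $d(Y)<s$ separates them. These partitions become finer as $s$ grows. All their classes together form a laminar family of at most $2|V|$ sets, which contributes $O(|V|)$ to the sum.

An $s$-light set $X$ is a union of classes of $\mathcal P_{2s}$. It also lies within one class of $\mathcal P_{s/k}$. Indeed, if $Y$ splits $X$ and $d(Y)<s/k$, then
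$$d(X\cap Y)+d(X\setminus Y)\le d(X)+2d(Y)<2s(1+1/k),$$
contradicting Lemma 5(a).

Consider a class of $\mathcal P_{s/k}$ made of $j\ge2$ classes of $\mathcal P_{2s}$. Contract each of these, and contract the rest of $V$. Proposition 8 shows that the class contains $O(j-1)$ sets that are $s$-light. So the number of $s$-light sets outside the laminar family is $O(|\mathcal P_{2s}|-|\mathcal P_{s/k}|)$.

Each unit increase of $|\mathcal P_s|$ contributes $\ln(2k)$ to the integral of this difference against $ds/s$. There are fewer than $|V|$ such increases. ∎

## 4. Constructing the predictions

### 4.1 One step

A *snapshot* is a quotient $A$ of $H$ with $N=|A|\ge k$. Call an edge of $A$ *small* if its size in $A$ is at most $\sqrt N$, and *large* otherwise. Let $t_A$ be the function $t$ of the hypergraph formed by the small edges.

View the vertices of a quotient $K$ of $A$ as subsets of $V(A)$. Call a vertex *ordinary* if it has at most $N^{1/4}$ elements. Let $u_A(K)$ be the number of ordinary vertices. Let $M_A(K)$ be the sum of $t_A(X)$ over all unions $X$ of vertices of $K$. Then
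$$|K|-N^{3/4}\le u_A(K)\le|K|,\qquad M_A(K)\le C_0|K|. \tag{4}$$
The last bound is Proposition 9 applied to the corresponding quotient of the small edges, where $t$ can only be larger.

The potential below has three terms. The first counts vertices. The second pays for vertices with $t_A>0$. The third prepares a later change of snapshot.

**Lemma 10.** *Let $K$ be a quotient of two snapshots $A$ and $A'$. Suppose that $N=|A|$ exceeds a large constant, $|K|\ge N^{0.9}$, and $0\le b\le2k(C_0|K|)^{1/k}$. Put*
$$\Psi=u_A+2kM_A+b\,M_{A'}^{1-1/k},\qquad \rho_e=\Psi(K/e)/\Psi(K).$$
*Then the vector $\hat q_e=\max\{0,\ \rho_e^k-N^{-1/5}(1-\rho_e^k)\}$ is sound.*

*Proof.* The words small, large and ordinary refer to $A$, and $d,\ell_j,\beta$ refer to its small edges. Write
$$u=u_A(K),\quad M=M_A(K),\quad M'=M_{A'}(K),\quad \Phi=u+2kM,\quad R=b(M')^{1-1/k}.$$
By (4), each of $u$, $\Phi$ and $\Psi(K)$ is $\Theta(|K|)$. We use the increasing concave functions $f(x)=1-(1-x)^k$ and $g(x)=1-(1-x)^{k-1}$ on $[0,1]$.

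For $e\in E(K)$, let $r_e$ be the number of its ordinary vertices, and let $\tau_e$ be the sum of their $t_A$-values. Let $m_e=M-M_A(K/e)$, which is the total $t_A$-value of the unions of vertices of $K$ that $e$ crosses. Then $\tau_e\le\min\{r_e,m_e\}$.

Contracting $e$ lowers $u_A$ by exactly $r_e$ if $e$ has a nonordinary vertex. Otherwise it lowers $u_A$ by $r_e-1$ or $r_e$. In the latter situation $r_e\ge2$, and $r_e>N^{1/4}$ if $e$ is large. Hence
$$u-u_A(K/e)\ge\begin{cases}r_e/2&\text{for every }e,\\(1-N^{-1/4})\,r_e&\text{for large }e.\end{cases} \tag{5}$$

We describe three experiments. Each outputs a set of edges of $A$, which contains a $k$-cut-set when the experiment succeeds.

*Experiment 1.* Choose a uniform ordinary vertex $v_1$, with pattern $(j_1,\dots,j_s)$. Choose $v_2,\dots,v_s$ independently and uniformly from the ordinary vertices with that pattern. Inside each $v_i$, take $j_i$ sets attaining $\ell_{j_i}(v_i)$. Output all edges of $A$ crossing any chosen set.

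The experiment succeeds if the $v_i$ are distinct. There are $O(1)$ patterns, so it fails with probability $O(1/u)$.

Given the pattern, each $v_i$ is uniform in its class. By (3), the expected weight of the small edges output is therefore at most
$$\frac1u\sum_{v\text{ ordinary}}\beta(v)\le\sum_{e\in E(K)\text{ small}}w_ep^1_e,\qquad\text{where } p^1_e=\frac{kr_e/2+k\tau_e}{u}.$$
A large edge is output only if it meets some $v_i$. No large edge lies inside an ordinary vertex, so such an edge belongs to $E(K)$. By concavity over the pattern classes, a large edge $e$ is output with probability at most $p^1_e:=g(r_e/u)$.

*Experiment 2.* Draw $k-1$ unions of vertices of $K$ independently, with probabilities $t_A(X)/M$. Output the edges crossing any of them. Each $e\in E(K)$ is output with probability $p^2_e=g(m_e/M)$.

The experiment succeeds if the Venn diagram of the sets has at least $k$ cells. While there are fewer than $k$ cells, a draw adds a cell unless it is one of the fewer than $2^k$ unions of cells. Since $t_A\le1$, the failure probability is $O(1/M)$.

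*Experiment 3.* Do the same with $t_{A'}$. The failure probability is at most $\min\{1,O(1/M')\}$. Edge $e$ is output with probability
$$p^3_e=1-\big(M_{A'}(K/e)/M'\big)^{k-1}=f(1-R_e/R),$$
where $R_e=b\,M_{A'}(K/e)^{1-1/k}$.

Run one of the three experiments, chosen with probabilities proportional to $u$, $2kM$ and $R$. Experiments of weight zero are omitted. The overall failure probability is $O((1+b)/|K|)=O(N^{-0.6})$. Let $p_e$ be the corresponding average of $p^1_e,p^2_e,p^3_e$.

We first bound the average $\bar p_e=(up^1_e+2kMp^2_e)/\Phi$ over the first two experiments. Put $x=2km_e/\Phi$ and $y=(u-u_A(K/e))/\Phi$. We claim that
$$\bar p_e\le(1+O(N^{-1/4}))\,f(x+y). \tag{6}$$

For large $e$, concavity gives $\bar p_e\le g(x+r_e/\Phi)\le f(x+r_e/\Phi)$. Then (6) follows from (5), because $f(a)/a$ is nonincreasing.

For small $e$, (5) and concavity give
$$\bar p_e\le ky+k\tau_e/\Phi+g(x).$$
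The middle term is at most $x(1-x)^{k-1}=f(x)-g(x)$, for the following reasons.

- If $x\le1/(2k)$, then $k\tau_e/\Phi\le x/2$ and $(1-x)^{k-1}\ge1/2$.
- Otherwise $x(1-x)^{k-1}=\Omega(1)$, since $1-x\ge u/\Phi$. On the other hand $k\tau_e/\Phi=O(N^{-0.4})$, since $\tau_e\le\sqrt N$.

Thus $\bar p_e\le ky+f(x)$. Also
$$f(x+y)-f(x)\ge ky(1-x-y)^{k-1}\ge ky-k^2y(x+y).$$
Since $y=O(N^{-0.4})$ and $x+y\le f(x+y)$, this proves (6).

Now $x+y$ and $1-R_e/R$ are the relative decreases of $\Phi$ and $R$ when $e$ is contracted. One more use of concavity gives
$$p_e\le(1+O(N^{-1/4}))(1-\rho_e^k).$$
Let $\pi$ be the probability of success. Conditioning on success,
$$\lambda\le\sum_{e\in E(K)\text{ small}}w_e\,p_e/\pi+\sum_{e\in E(K)\text{ large}}w_e\min\{1,p_e/\pi\}.$$
For large $N$ we have $p_e/\pi\le(1+N^{-1/5})(1-\rho_e^k)$. For small $e$ this last quantity is at most $1$, because $\rho_e\ge(u-\sqrt N)/\Psi(K)=\Omega(1)$. So every coefficient above is at most $1-\hat q_e$, as required. ∎

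### 4.2 Proof of Theorem 4

Put $\gamma=1/(100k)$. Each history carries a pair of snapshots $(A,A')$, of sizes $N$ and $N'$. The initial pair is $(H,H)$. When $e$ is contracted in $K=K_h$, update the pair as follows.

- **Jump.** If $z_e<N^{-\gamma}$, the new pair is $(K/e,K/e)$.
- **Handover.** Otherwise, if $|K/e|\le (N')^{0.98}$, the new pair is $(A',K/e)$.
- In all other cases, keep the pair.

These rules maintain
$$N^{0.97}\le N'\le N,\qquad (N')^{0.98}<|K_h|\le N'.$$
The only case to check is a handover, where $|K/e|\ge N^{-\gamma}(N')^{0.98}\ge(N')^{0.97}$. In particular $|K_h|\ge N^{0.95}$.

Define $\Psi$ as in Lemma 10, with
$$b=2k\big(C_0(N')^{0.98}\big)^{1/k}.$$
Let $\Psi_h$ be its value at $K_h$, using the pair carried by $h$. By (4), $\Psi_h=O(|K_h|)$. Also $\Psi_h\ge|K_h|/2$ if $N$ is large or the last step was a jump.

Fix a sufficiently large constant $N_0$. If $N<N_0$, set $q^h=\theta$. If $N\ge N_0$, set
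$$q^h=(1-\varepsilon)\hat q+\varepsilon\theta,\qquad \varepsilon=N^{-\gamma/2}.$$
These vectors are sound by Lemma 10. We now bound $q^h_e$ for a step made with $N\ge N_0$. Below, $\Psi$ and $\rho_e$ use the pair held before the step.

*Jumps.* By (1),
$$q^h_e\ge\varepsilon(z_e/k)^{k-1}\ge k^{1-k}N^{\gamma/2}z_e^k\ge(\Psi_{he}/\Psi_h)^k. \tag{7}$$
The last inequality holds because $\Psi_{he}/\Psi_h=O(z_e)$.

*Other steps.* Here $|K/e|\ge N^{0.94}$, so $\Psi(K/e)\ge|K/e|/2$. It follows that $\rho_e^{-k}=O(N^{\gamma k})=O(N^{0.01})$. Using $1-\rho_e^k\le k(1-\rho_e)$, we get
$$\hat q_e\ge\rho_e^k\big(1-\varepsilon(1-\rho_e)\big).$$
By (1), $\theta_e\ge\rho_e^k\theta_e\ge\rho_e^k(1-2k(1-z_e))$. Therefore
$$q^h_e\ge\rho_e^k\big(1-\varepsilon(1-\rho_e)-2k\varepsilon(1-z_e)\big)\ge\rho_e^k\,(\rho_ez_e)^{4k\varepsilon}. \tag{8}$$
The last step uses $1-a\ge \exp(-2a)$ for $0\le a\le1/2$, and $1-a\le\ln(1/a)$ for $a>0$.

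If the pair is kept, then $\Psi_{he}=\rho_e\Psi_h$. At a handover, put $j=|K/e|$ and compare the three terms of $\Psi_{he}$ with $\Psi(K/e)$.

1. The first term is at most $j\le u_A(K/e)+N^{3/4}$.
2. The second is $2kM_{A'}(K/e)$. This is at most $b\,M_{A'}(K/e)^{1-1/k}$, because $M_{A'}(K/e)\le C_0(N')^{0.98}$.
3. The third is $O(j^{0.98/k}j^{1-1/k})=O(j^{1-2\gamma})$.

Since $j\ge N^{0.94}$ and $\Psi(K/e)\ge j/2$, we obtain
$$\Psi_{he}\le(1+\varepsilon)\Psi(K/e)=(1+\varepsilon)\rho_e\Psi_h. \tag{9}$$

*Multiplying the bounds.* Divide the history into *epochs*, each ending at a jump, a handover or the end of the history. Within an epoch, the product of $\rho_ez_e$ over the non-jump steps telescopes and is $\Omega(N^{-2})$. By (7)–(9), the product of the $q^h_e$ over an epoch with $N\ge N_0$ is at least
$$(\Psi_{\rm end}/\Psi_{\rm start})^k\exp\big(-O(N^{-\gamma/2}\log N)\big).$$

From one epoch to the next, $N'$ falls to at most $(N')^{1-\gamma}\le N'/2$. Since $N\ge N'$, the error terms in the exponents sum to $O(1)$. The ratios of potentials telescope. This proves the theorem for histories whose steps are all made with $N\ge N_0$.

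Once $N<N_0$, fewer than $N_0$ steps remain, and each has $\theta_e=\Omega(1)$ by (1). These steps cost only a constant factor. ∎

## 5. The algorithm

The algorithm computes neither the predictions nor $\lambda$ in advance. The predictions are used only to bound the size of its search tree.

**The tree.** Define a random tree whose nodes are copies of histories, rooted at the empty history. At a node with quotient $K$, divide the admissible edges into two classes,
$$S_1=\{e:\theta_e\ge\tfrac12\},\qquad S_2=\{e:0<\theta_e<\tfrac12\}.$$
For each nonempty class $S$, independently draw a uniform $U\in[0,1)$. Also draw independent edges $e_1,e_2,\ldots$ from $S$, with probabilities proportional to their weights. The $i$th child of this class contracts $e_i$ and has *label*
$$w(E(K))-\frac{w(S)}{i-U}.$$
Labels increase with $i$. All random choices are made only when needed.

**One run.** Keep a priority queue holding the next unexplored child of each class of each explored node. Repeatedly explore the child with the smallest label, and charge it the number of vertices of its parent. At a terminal node, record the $k$-cut-set $E(K)$. Stop when the queue is empty or the total charge exceeds $C_1n^k\ln^2n$, for a large constant $C_1$.

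Exploring a child of $K$ takes time $O(m|K|+\log n)$. We may assume $m\ge\log_2n$, since otherwise we can test all edge subsets. So a run takes time $O(mn^k\log^2n)$.

Let $\mathcal T$ be the subtree reachable from the root through labels at most $\lambda$. A run explores all of $\mathcal T$ before any other node, unless it exhausts its budget first. A node of $\mathcal T$ has $\lfloor w(S)/\Delta(K)+U\rfloor$ children in $\mathcal T$ from class $S$. This number has mean $w(S)/\Delta(K)$. So the expected number of copies of a history $h$ in $\mathcal T$ is $\mu(h)$.

**Lemma 11.** *The expected total charge of $\mathcal T$ is $O(n^k\log n)$.*

*Proof.* Put $\eta=1/(2\ln n)$. Replace each vector $q$ from Theorem 4 by the sound vector $q'=(1-\eta)q+\eta\theta$, and let $Q'$ denote the resulting products. By (1),
$$q'_e\ge q_e\big(1-\eta(1-\theta_e)\big)\ge q_ez_e^{4k\eta}.$$
The product of the $z_e$ along a history is at least $1/n$, so $Q'(h)=\Omega(Q(h))$.

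Suppose $|K_h|=i$ and the parent of $h$ has $j$ vertices. Using $q'_e\ge\eta\theta_e$ for the last step gives
$$Q'(h)=\Omega\big((j/n)^k\,\eta\,(i/j)^{k-1}\big)=\Omega\Big(\frac{j\,i^{k-1}}{n^k\log n}\Big).$$
No history with $i$ vertices extends another. By (2), the expected total charge of the nodes with $i$ vertices is $O(n^k\log n/i^{k-1})$. Sum over $i$, using $k\ge3$. ∎

**Lemma 12.** *Each minimum $k$-cut-set $F$ appears at a terminal node of $\mathcal T$ with probability at least $1/(1+24k\ln n)$.*

*Proof.* Consider a nonterminal node $h$ of $\mathcal T$ that avoids $F$. Write $\Delta=\Delta(K_h)$. Sums below are over edges of $K_h$. Put
$$a=\frac1\Delta\sum_{e\notin F}w_e(1-\theta_e)\le1.$$
Soundness of $\theta$ gives $\sum_{e\in F}w_e\theta_e\le a\Delta$. Hence $w(S_1)\le(1+2a)\Delta$. The definition of $a$ gives $w(S_2\setminus F)\le2a\Delta$.

Let $J_i$ count the children of $h$ in $\mathcal T$ from class $S_i$. Let $\xi_i$ count those that avoid $F$, and put $\xi=\xi_1+\xi_2$. Then $\mathbb E\xi=1$. We bound the three contributions to $\mathbb E[\xi(\xi-1)]$.

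- Since $J_1\le1+\lfloor2a+U\rfloor\le3$, we have $\mathbb E[\xi_1(\xi_1-1)]\le6a$.
- The variance of $J_2$ is at most its mean, so $\mathbb E[J_2(J_2-1)]\le(\mathbb EJ_2)^2$. The edges are drawn independently, so $\mathbb E[\xi_2(\xi_2-1)]\le(\mathbb E\xi_2)^2\le2a$.
- The classes are independent, so $2\,\mathbb E[\xi_1\xi_2]\le4a$.

Thus $\mathbb E[\xi(\xi-1)]\le12a$.

Let $Z_h$ count the terminal nodes avoiding $F$ in the subtree of $\mathcal T$ rooted at $h$. As in the proof of Theorem 1, $\mathbb EZ_h=1$, and each such node has edge set $F$. Subtrees of different children are conditionally independent. Using (1),
$$\mathbb EZ_h^2=\sum_{e\notin F}\frac{w_e}\Delta\,\mathbb EZ_{he}^2+\mathbb E[\xi(\xi-1)]\le\sum_{e\notin F}\frac{w_e}\Delta\Big(\mathbb EZ_{he}^2+24k\ln\frac1{z_e}\Big).$$
By induction, $\mathbb EZ_h^2\le1+24k\ln|K_h|$. Apply $\Pr[Z_h>0]\ge(\mathbb EZ_h)^2/\mathbb EZ_h^2$ at the root. ∎

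**Proof of Theorem 2.** By Lemma 11 and Markov's inequality, for large $C_1$ the charge of $\mathcal T$ exceeds the budget with probability at most half the bound in Lemma 12. So one run records each fixed minimum $k$-cut-set with probability $\Omega(1/\log n)$.

By Theorem 1 and a union bound, $O(\log^2n)$ independent runs record all of them with high probability. Output the distinct recorded sets of smallest weight. The total time is $O(mn^k\log^4n)$. ∎
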